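\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ID}{\mathbf 1}
\newcommand{\cO}{{\cal O}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cR}{{\cal R}}
\newcommand{\pf}[1]{\vskip 0.2cm\noindent{\bf #1.}}
\newcommand{\fine}{\hfill$\bigtriangleup$\vskip 0.2cm}

\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{rmk}[df]{Remark}
\theoremstyle{plain}
\newtheorem{lm}[df]{Lemma}
\newtheorem{thm}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}

\begin{document}
\title{{\bf Dehn twists and the classical solutions of the Schlesinger systems.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which solutions of the Schlesinger systems are classical near a
fixed singularity, in every rank, for any number of poles and with no
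assumption on the monodromy. A solution is classical over the field of
meromorphic germs at a collision of poles if and only if a power of the
corresponding Dehn twist fixes the character of its monodromy. Hence, for a
globally classical solution, the monodromies along all simple closed curves
have only finitely many eigenvalues in total. If all local monodromies but two
are multiples of pseudo-reflections, we deduce that a solution is classical
exactly when its character has a finite braid orbit. This is sharp. We
construct classical solutions with infinite orbit and irreducible monodromy in
rank $3$, and with Zariski dense monodromy in rank $5$. We also show that being
classical is not preserved by complex conjugation of the monodromy. The main
idea is to regard a solution as a non-archimedean meromorphic function of the
twist parameters.
\end{abstract}

\section{Introduction.}

The {\it Schlesinger system}\/ of rank $m$ is the system
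\begin{equation}
{\partial A_i\over\partial u_j}={[A_i,A_j]\over u_i-u_j}\quad(i\neq j),\qquad
{\partial A_i\over\partial u_i}=-\sum_{j\neq i}{[A_i,A_j]\over u_i-u_j}
\label{sch}
\end{equation}
for $m\times m$ matrices $A=(A_1,\dots,A_n)$ depending on distinct points
$u_1,\dots,u_n$. It deforms the Fuchsian system
\begin{equation}
{{\rm d}\Phi\over{\rm d}\lambda}=\sum_{k=1}^n{A_k\over\lambda-u_k}\,\Phi
\label{fuchs}
\end{equation}
without changing its monodromy representation $\rho$. We write
$M_1,\dots,M_n,M_\infty$ for the monodromy matrices, with
$M_1\cdots M_nM_\infty=\ID$, and $\chi={\rm tr}\,\rho$ for the
{\it character.}\/ The solutions of (\ref{sch}) are meromorphic on the
universal covering of the configuration space \cite{Mal,Mi}, and their
branching is described by the action of the pure braid group on $\rho$. For
$m=2$ one obtains the Garnier systems, and for $m=2$, $n=3$ the Painlev\'e VI
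equation.

We ask which solutions can be expressed by classical functions. The following
definition covers all of Umemura's admissible operations \cite{Um,Maz},
including the solution of arbitrary first order algebraic differential
equations.

\begin{df}
Let $L\supset\C(t)$ be a differential field. A finite tuple $f$ in a
differential extension of $L$ is {\it classical over $L$}\/ if it lies in the
last term of a tower $L=L_0\subset L_1\subset\dots\subset L_k$ of differential
fields in which each $L_{i+1}$ is
\begin{description}
\item[i)] finitely generated of transcendence degree at most $1$ over $L_i$, or
\item[ii)] generated by a solution of a linear differential system over $L_i$, or
\item[iii)] generated by a point of a complex abelian variety whose logarithmic
derivative is defined over $L_i$.
\end{description}
If only algebraic steps and steps ii) occur, $f$ is {\it linear over $L$.}\/ A
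solution of (\ref{sch}) is {\it classical}\/ if each of its branches,
restricted to any affine line $u(t)$ on which it is defined, is classical over
$\C(t)$.
\label{classic}
\end{df}

Watanabe \cite{Wat} classified the non-algebraic classical solutions of
Painlev\'e VI. Mazzocco \cite{Maz} deduced that their monodromy is reducible or
has a scalar generator. She showed that these two conditions give classical
solutions and reductions of all Garnier systems, and she expected that in their
absence a classical solution must be algebraic. Dubrovin and Mazzocco \cite{DM}
extended the two mechanisms to every rank and asked which solutions of
(\ref{sch}) are classical. Cantat and Loray \cite{CL} studied the
irreducibility of Painlev\'e VI through the braid group action, and Iwasaki
\cite{Iw} used the action of a Dehn twist to study its finitely branched
solutions at a fixed singularity. In rank two, finite braid orbits correspond
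to algebraic solutions \cite{Cou}, and they have been classified
\cite{LT,LLL,BM}.

We give a necessary and sufficient condition at each fixed singularity, valid
for every individual solution in every rank. A {\it collision}\/ is a line of
the form
\begin{equation}
u(t)=(a_1t,\dots,a_pt,\ b_{p+1},\dots,b_n),
\label{coll}
\end{equation}
up to a translation and a relabelling of the poles. Here the $a_i$ are
distinct, and the $b_j$ are distinct and non-zero. For small $t>0$, let
$\gamma$ be a circle separating the first $p$ poles from the others. In a
suitable basis of loops its monodromy is $M_\gamma=M_1\cdots M_p$. The
{\it Dehn twist}\/ $T_\gamma$, which corresponds to one turn of $t$ around $0$,
conjugates $M_1,\dots,M_p$ by $M_\gamma$ and fixes the other matrices. Let $K$
be the field of germs of meromorphic functions at $t=0$.

\begin{thm}
Let $A(t)$ be any solution of the Schlesinger system along a collision. The
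following are equivalent:
\begin{description}
\item[a)] $A(t)$ is classical over $K$;
\item[b)] $T_\gamma^N$ fixes $\chi$ for some $N\geq1$;
\item[c)] $A(t)$ is linear over $K$.
\end{description}
\label{thmloc}
\end{thm}

\begin{rmk}
Resonances, Jordan blocks, scalar generators and reducible monodromy are all
allowed. Condition b) is easy to test. For example, if
$\langle M_1,\dots,M_p\rangle$ and $\langle M_{p+1},\dots,M_\infty\rangle$ are
both irreducible, Schur's lemma shows that it holds exactly when a power of
$M_\gamma$ is scalar.
\end{rmk}

Applying Theorem \ref{thmloc} to all collisions we obtain

\begin{thm}
Let $A(u)$ be a classical solution of the Schlesinger system.
\begin{description}
\item[a)] There is $N\geq1$ such that $T_\gamma^N$ fixes $\chi$ for every simple
closed curve $\gamma$ on the punctured sphere.
\item[b)] The eigenvalues of all the matrices $\rho(\gamma)$, with $\gamma$
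simple, form a finite set. Each of them has a positive power in the group
generated by the eigenvalues of $M_1,\dots,M_n,M_\infty$.
\end{description}
In the other direction, every solution whose character has a finite braid orbit
is classical.
\label{thmglob}
\end{thm}

Call $M$ a {\it pseudo-reflection}\/ if $M-\ID$ has rank at most one.

\begin{thm}
Suppose that all but at most two of $M_1,\dots,M_n,M_\infty$ are scalar
multiples of pseudo-reflections. Then the solution is classical if and only if
$\chi$ has a finite braid orbit.
\label{thmrefl}
\end{thm}

This covers the Fuji--Suzuki--Tsuda systems in every rank (see \cite{GIL}) and
the systems with rank one residues that arise from Frobenius manifolds. For
$m=2$ the hypothesis always holds, and the conclusion is the one expected in
\cite{Maz}. In higher rank that expectation fails.

\begin{thm}
Let $n=3$. There are solutions with irreducible monodromy, no scalar generator
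and infinite braid orbit of each of the following kinds:
\begin{description}
\item[a)] a classical solution of rank $3$, for which one generator is a
pseudo-reflection;
\item[b)] a classical solution of rank $5$, with monodromy Zariski dense in
$GL_5(\C)$;
\item[c)] a classical solution of rank $5$, with monodromy $\rho$, such that no
solution with the complex conjugate monodromy $\bar\rho$ is classical.
\end{description}
\label{thmex}
\end{thm}

\begin{rmk}
By a), the number two in Theorem \ref{thmrefl} is optimal. By c), the necessary
conditions of Theorem \ref{thmglob} are not sufficient, and we do not give a
global criterion for arbitrary monodromy. In fact c) shows that no condition on
the matrices $M_k$ that is invariant under the automorphisms of $\C$ can be
such a criterion.
\end{rmk}

\begin{rmk}
In \cite{Maz} a function is tested only on the lines parallel to the axes. Our
proof uses one line for each $\gamma$. When $\gamma$ encloses just two poles
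$u_i,u_j$, this line can be taken parallel to an axis.
\end{rmk}

The proof that a) implies b) in Theorem \ref{thmloc} goes as follows. Near a
collision, the solution is obtained by gluing two linear systems along
$\gamma$. This goes back to Jimbo \cite{Jim}, and we use the Fredholm
determinant of Gavrylenko--Lisovyy \cite{GL} and
Cafasso--Gavrylenko--Lisovyy \cite{CGL}. Its terms of degree $k$ in the gluing
matrix vanish to order about $k^2$ at $t=0$. It is therefore an entire function
of the twist parameters over the non-archimedean field of Laurent series in
$t$. We show that, for a classical solution, the resulting non-archimedean
meromorphic functions are rational. Finally, if a fundamental matrix depends
rationally on a parameter, its character is constant.

Section 2 contains the preliminaries. The theorems are proved in Section 3.

\section{Isomonodromic families and classical functions}

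\subsection{Isomonodromic families}

In this subsection only finitely generated differential fields over $\C$
matter, and we regard them as fields of meromorphic germs at a general point
$t_0$.

\begin{df}
A {\it family over $L$}\/ is a multivalued matrix $\Phi(\lambda,t)$ with the
following properties. It is holomorphic and invertible away from $\infty$ and
finitely many points $\lambda=u_k(t)\in L$, where it has moderate growth. Its
monodromy is independent of $t$. The entries of
$\partial_\lambda\Phi\,\Phi^{-1}$ and $\partial_t\Phi\,\Phi^{-1}$ lie in
$L(\lambda)$. Singular points with trivial monodromy are allowed.
\end{df}

A solution $A$ of (\ref{sch}) along a line gives a family $\Phi_A$ over
$\C(t,A)$, defined by (\ref{fuchs}) and
$\partial_t\Phi_A=-\sum_k\dot u_kA_k(\lambda-u_k)^{-1}\Phi_A$. In the
coordinates $y=\lambda-u_k(t)$ and $y=1/\lambda$, the second equation has no
pole at $y=0$, and at $\infty$ its matrix vanishes. Hence near each singular
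point $\Phi_A$ has the form
\begin{equation}
H_k(y,t)\,\Phi^0_k(y),\qquad\hbox{with}\quad H_\infty(0,t)=\ID.
\label{local}
\end{equation}
Here $H_k$ is holomorphic and invertible, and $\Phi_k^0$ is a fundamental
matrix of a regular singular system and does not depend on $t$.

The next two lemmata are versions of results in \cite{DM,Cou}, with no
restriction on the exponents.

\begin{lm}
Let $\Phi$ be a family over $L$. Let $\tilde\Phi$ have the same monodromy and
be holomorphic and invertible away from the singular points of $\Phi$. Suppose
that $\tilde\Phi$ has the form (\ref{local}) at each of these points, in a
coordinate $y$ that is a M\"obius function of $\lambda$ over $L$. Then the
coefficients of $\partial_\lambda\tilde\Phi\,\tilde\Phi^{-1}$ are linear over
$L$, and so is $\tilde\Phi(\lambda_0,t)$ for each regular point
$\lambda_0\in\C$.
\label{gauge}
\end{lm}

\pf{Proof} The matrix $E_k=\Phi\,(\Phi_k^0)^{-1}$ is meromorphic at $y=0$. The
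orders of the poles of $E_k^{\pm1}$ are bounded independently of $t$, because
some bound holds for uncountably many $t$. In the variables $(y,t)$ we have
compatible equations
$$
\partial_yE_k=BE_k-E_kB^0,\qquad \partial_tE_k=CE_k,
$$
with matrices $B,B^0,C$ over $L((y))$. The solutions of the first equation over
$L((y))$ form a finite-dimensional $L$-space $V$, stable under $\partial_t-C$.
For any extension $L'$, its solutions over $L'((y))$ form $V\otimes_LL'$. So
the coordinates of $E_k$ in a basis of $V$ solve a linear differential system
over $L$. Thus all Laurent coefficients of all the $E_k$ lie in one linear
extension $L'$ of $L$.

The matrix $R=\tilde\Phi\Phi^{-1}$ is single valued and $RE_k=H_k$, so $R$ is
rational with poles of bounded order. It satisfies finitely many linear
conditions over $L'$: each $RE_k$ is holomorphic, and $RE_\infty=\ID$ at $y=0$.
For any other solution $R_1$ of these conditions, $R_1R^{-1}$ is holomorphic on
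the sphere and equals $\ID$ at infinity. Hence $R$ is the only solution, and it
is defined over $L'$. Finally, $\Phi(\lambda_0,t)$ solves a linear system over
$L$. \fine

\begin{lm}
{\rm a)} If every composition factor of $\rho$ is the monodromy of a family
over $L$, then $\rho$ is the monodromy of a family over a linear extension of
$L$.

{\rm b)} Let $\rho$ be irreducible. If a power of $T_\gamma$ fixes its class,
then along (\ref{coll}) it is the monodromy of a family over a finite extension
of $K$. If its braid orbit is finite, then along any line it is the monodromy
of a family over a finite extension of $\C(t)$.
\label{exist}
\end{lm}

\pf{Proof} a) By induction, let $\rho$ be an extension of $\rho_2$ by $\rho_1$,
both given by families over $L$. Its class lies in the first cohomology of
${\rm Hom}(\rho_2,\rho_1)$. By the comparison theorem for regular singularities
\cite{Del}, this class is a horizontal section of the Gauss--Manin connection
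on algebraic de Rham cohomology, which is a linear system over $L$. So, over a
linear extension of $L$, it is represented by a rational form
$b\,{\rm d}\lambda$ with $\nabla_tb=\nabla_\lambda c$ for some rational $c$.
The block triangular systems with off-diagonal blocks $b$ and $c$ define the
required family.

b) Suppose that $T_\gamma^N$ fixes the class of $\rho$, and put $t=s^N$. The
space $\{0<|s|<\epsilon,\ \lambda\neq u_k(s^N)\}$ has as fundamental group the
semidirect product of that of the fibre with $\Z$, acting by $T_\gamma^N$. So
$\rho$ extends to this group. By Deligne's existence theorem \cite{Del}, it
comes from a meromorphic flat connection with regular singularities on
${\mathbb P}^1\times\{|s|<\epsilon\}$. After shrinking $\epsilon$, relative
GAGA gives a meromorphic frame. In it, the connection matrices are rational in
$\lambda$ over $K(s)$. The second case is the same, over a finite covering of
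the punctured line; the representation extends because the fundamental group of
this covering is free. \fine

\subsection{Orthogonality to the constants}

We use some standard differential algebra, inside a universal differential
field. Two extensions of $L$ are {\it independent}\/ if they are algebraically
independent over $L$. Let $L$ be algebraically closed. A tuple $f$ is
{\it orthogonal to the constants}\/ over $L$ if, for every $L'\supset L$
independent of $L\langle f\rangle$, all constants of $L'\langle f\rangle$ are
algebraic over $L'$. We need two facts.

\begin{description}
\item[(O1)] Let $f$ be orthogonal to the constants over $L$. Then so is every
tuple algebraic over $L\langle f\rangle$. The property persists over
algebraically closed extensions of $L$ independent of $f$. Moreover $f$ is
independent of all extensions of $L$ of the types ii) and iii), since these are
generated by constants after a base change.
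\item[(O2)] Suppose that $f$ is not orthogonal to the constants over $L$, and
that $L\langle f\rangle$ has the same constants as $L$. Then some differential
field $F$ with $L\subsetneq F\subset L\langle f\rangle$ is contained in a
strongly normal extension of $L$. See \cite[Ch.~7, \S4]{Pil} and
\cite[\S2.1]{JM}.
\end{description}

The steps of type i) are handled by an argument in the spirit of Painlev\'e.

\begin{lm}
Let $L\supset\C(t)$ be algebraically closed, and let $A$ solve (\ref{sch})
along a line, in some extension of $L$. Let $c$ be algebraic over $L(A)$, and
suppose that $L\langle c\rangle$ has transcendence degree $1$ over $L$. Then
$c$ is not orthogonal to the constants over $L$.
\label{order1}
\end{lm}

\pf{Proof} We may assume $L\langle c\rangle=L(c)$. Let $Z$ and $X$ be the
varieties with generic points $(A,c)$ and $c$. They are defined, with their
vector fields, over a differential field finitely generated over $\Q$. By
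Seidenberg's theorem \cite{Sei} we may take it to consist of meromorphic
functions of $t$ on a disc. We obtain families $Z_t\to X_t$, where $X_t$ is a
curve. Near a general point $z_0\in Z_{t_0}$ there are compatible local flows
$\phi_t:Z_{t_0}\to Z_t$ and $\psi_t:X_{t_0}\to X_t$.

For $t$ near $t_0$, $A(t)$ is a meromorphic function of $A(t_0)$ on the whole
space of matrices. Indeed, it is found from a Riemann--Hilbert problem on small
circles around the poles, whose jump is entire in $A(t_0)$, and the analytic
Fredholm theorem applies \cite{Mal,Mi}. Choose an algebraic curve in $Z_{t_0}$
through $z_0$, \'etale over $X_{t_0}$ at $z_0$. On it $A\circ\phi_t$ is
meromorphic, and $c\circ\phi_t$ is algebraic over $A\circ\phi_t$. Hence
$\psi_t$ is algebraic over the field of meromorphic functions on a Zariski open
subset of $X_{t_0}$. The same holds for $\psi_t^{-1}$.

So the graph of $\psi_t$ lies on a closed analytic curve, in a product of
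Zariski open sets, whose two projections have fibres of bounded cardinality.
This curve has finite area. By the theorems of Bishop \cite{Bis} and Chow it is
algebraic.

Use a rational function on $X$ as a local coordinate, and write $\psi_t$ as
$\eta(t,\xi)$, with $\xi$ the initial value. For some $e$, the functions
$\xi^i\eta^j$, $0\leq i,j\leq e$, are linearly dependent for uncountably many
$t$. Their Wronskian in $\xi$ thus vanishes identically, and they are dependent
over the field $L'$ of meromorphic germs in $t$. So the constant $\xi$, which
is transcendental over $L'$, is algebraic over $L'(\eta)$. As $\psi_t$ is a
generic solution of the equation on $X$ over $L'$, the lemma follows. \fine

\begin{prop}
Let $L$ and $A$ be as in Lemma \ref{order1}, with $A$ classical over $L$. If
$f$ is linear over $L(A)$ and orthogonal to the constants over $L$, then $f$
lies in $L$.
\label{orth}
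\end{prop}

\pf{Proof} Suppose not. Take a tower for $A$, followed by one for $f$. Let $L'$
be the algebraic closure of the last field in it that is independent of $f$. By
(O1), the next step is of type i). It is generated by a tuple $c$ of
transcendence degree $1$ over $L'$, algebraic over $L'\langle f\rangle$. So $c$
is orthogonal to the constants over $L'$. By Lemma \ref{order1}, $c$ is not
algebraic over $L'(A)$, and hence it is independent of $A$. By (O1), it is then
independent of every linear extension of $L'(A)$, in particular of $f$. This is
a contradiction. \fine

\section{Dehn twists and classical solutions}

\subsection{A non-archimedean differential field}

Let $1,\sigma_1,\dots,\sigma_d$ be complex numbers, linearly independent over
$\Q$. On $\C(t,w_1,\dots,w_d,\ell)$ consider the derivation
$$
\delta t=t,\qquad \delta w_j=\sigma_jw_j,\qquad\delta\ell=1.
$$
This is the field $\C(t,t^{\sigma_1},\dots,t^{\sigma_d},\log t)$ with
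$\delta=t\,{\rm d}/{\rm d}t$. The constants of its algebraic closure are the
complex numbers.

Let $w$ be one of $w_j$, $w_j^{-1}$, $\ell$, and put
$\sigma=\sigma_j,\ -\sigma_j,\ 0$ respectively. Let $\kappa$ be the algebraic
closure of the field generated over $\C$ by the other variables among
$w_1,\dots,w_d,\ell$. Give $\kappa((t^{1/e}))$ the absolute value that is
trivial on $\kappa$ and has $|t|=1/2$. Let $\cO$ be the ring of series
$$
y=\sum_{\nu\in\frac1e\Z}y_\nu w^\nu,\qquad y_\nu\in\kappa((t^{1/e})),
$$
with $e$ depending on $y$, such that for all large $r$ we have
$|y_\nu|r^\nu\to0$ as $\nu\to\pm\infty$. These are the germs of analytic
functions on a punctured neighbourhood of $w=\infty$. The norms
$|y|_r=\max|y_\nu|r^\nu$ are multiplicative. The derivation $\delta$ acts term
by term, and
\begin{equation}
|\delta y|_r\leq|y|_r\qquad\hbox{for large }r.
\label{bound}
\end{equation}
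Let $\cM$ be the fraction field of $\cO$. Let $\cF\subset\cO$ consist of the
series with $y_\nu=0$ for $\nu\gg0$, that is, those for which $|y|_r$ is
bounded by a power of $r$. By Puiseux's theorem, $\cF$ is an algebraically
closed field. It contains $K$.

In the next lemma, b) is a relative of the non-archimedean Malmquist theorems
\cite{Bou}, and d) is the reduction argument of Berkovich and Cherry
\cite{Ber,Ch}.

\begin{lm}
{\rm a)} If $y\in\cO$ satisfies a non-zero linear differential equation over
$\cF$, then $y\in\cF$.

{\rm b)} Let $Y\neq0$ be a vector over $\cM$ with $\delta Y=\Omega Y+hY$, where
$\Omega$ is a matrix over $\cF$ and $h\in\cM$. Then $Y$ is proportional to a
vector over $\cF$.

{\rm c)} The field of constants of $\cM$ is $\C$.

{\rm d)} For a complex abelian variety $J$, we have $J(\cM)=J(\cF)$.
\label{nonarch}
\end{lm}

\pf{Proof} a) Let $\sum a_i\delta^iy=0$. Dividing by a monomial in $t$ and $w$,
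we may assume that $|a_i-\alpha_i|_r<1$ for all large $r$, with
$\alpha_i\in\kappa$ not all zero. For large $r\notin2^\Q$, the series $y$ has a
unique largest monomial $c\,t^\mu w^\nu$, where $c\in\kappa^*$. The largest
terms of the equation give
$$
\sum_i\alpha_i(\delta+\mu+\nu\sigma)^ic=0.
$$
So the fixed operator $\sum\alpha_i\delta^i$ annihilates $c\,t^\mu w^\nu$ if
$w\neq\ell$, and $c\,t^\mu$ if $w=\ell$. Such monomials with distinct $\mu$ are
linearly independent over $\C$. Hence only finitely many $\mu$ occur as $r$
varies. But if $y\notin\cF$, then $\nu\to+\infty$ with $r$, so
$|t|^\mu=|y_\nu|\to0$. This is a contradiction.

b) Multiplying $Y$ by a scalar changes only $h$. We may therefore assume that
its coordinates are analytic in $w^{1/e}$ for $|w|\geq r_0$. Dividing by a
Weierstrass product, we may also assume that they have no common zero. Enlarge
$r_0$ so that $\Omega$ has no poles there. The formulae
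$h=(\delta Y_i-(\Omega Y)_i)/Y_i$ show that $h$ has no poles. Choosing $i$ with
$|Y_i|_r$ maximal and using (\ref{bound}), we get
$|h|_r\leq\max(1,|\Omega|_r)$. Thus $h\in\cF$, and a) applies to each $Y_i$.

c) Let $y\neq0$ be a constant. By b), applied to $(1,y)$, we have $y\in\cF$.
Let $y_\nu w^\nu$ be its highest term and $c\,t^\mu$ the lowest term of
$y_\nu$. As in a), $c\,t^\mu w^\nu$ is a constant if $w\neq\ell$, and
$c\,t^\mu$ is a constant if $w=\ell$. So $\mu=0$ and $c\in\C$, and $\nu=0$ if
$w\neq\ell$. If $w=\ell$, the coefficient of $t^0\ell^{\nu-1}$ in $\delta y$
gives $c_1\in\kappa$ with $\delta(c_1+\nu c\ell)=0$. Since $\ell\notin\kappa$,
again $\nu=0$. The same conclusion cannot hold for $y-c$, so $y=c$.

d) Embed $J$ in a complex projective space. Write a point of $J(\cM)$ as
$(Y_0:Y_1:\dots)$, with coordinates that are analytic and have no common zero
on the Berkovich annulus $|w^{1/e}|\geq r_0$. The residue field at each point
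of this annulus is $\kappa$ or a rational function field over $\kappa$. Since
$J$ contains no rational curves, the reduction of $(Y_0:Y_1:\dots)$ at that
point lies in $J(\kappa)$. The condition that it equals $(1:c_1:\dots)$ reads
$|Y_i-c_iY_0|<|Y_0|$, so it is open. The annulus is connected, so the reduction
is constant. After renumbering, all $Y_i/Y_0$ are therefore analytic and
bounded, and they lie in $\cF$. \fine

\begin{prop}
Every tuple in $\cM$ is orthogonal to the constants over $\cF$.
\label{closed}
\end{prop}

\pf{Proof} Otherwise, by (O2) and Lemma \ref{nonarch} c), some field
$\cF\subsetneq F\subset\cM$ lies in a strongly normal extension $E$ of $\cF$.
As $\cF$ is algebraically closed, Kolchin's theory \cite[Ch.~VI]{Kol} gives the
following description. The Galois group $G$ is a connected complex algebraic
group, $E=\cF(g)$ for some $g\in G(E)$, and $G$ acts on $g$ by right
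translations. Also $F=E^H$ for a closed subgroup $H\neq G$. Shrinking $E$, we
may assume that $G$ acts faithfully on $G/H$. Then $H$ acts faithfully on a jet
space at the base point, so $H$ is affine.

Let $G_{\rm aff}$ be the largest connected affine subgroup of $G$. The image of
$g$ in the abelian variety $G/HG_{\rm aff}$ is defined over $F$. By Lemma
\ref{nonarch} d) it is defined over $\cF$, so it is fixed by all translations.
Hence $G=HG_{\rm aff}$, and $G$ is affine.

By Chevalley's theorem, $H$ is the stabiliser of a line $\C v$ in a
representation of $G$. In this representation $\delta g\,g^{-1}$ is defined
over $\cF$. The line spanned by $gv$ is defined over $F$, and a generator of it
over $F$ satisfies the hypothesis of Lemma \ref{nonarch} b). So this line is
defined over $\cF$. Therefore $G$ stabilises $\C v$, contrary to $H\neq G$.
\fine

We now connect $\cM$ with functions of a complex variable. Fix $q\geq1$. Let
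$\cR$ be the ring of series
$$
\sum c_{\mu\nu k}\,t^\mu w_1^{\nu_1}\cdots w_d^{\nu_d}\ell^k,\qquad
c_{\mu\nu k}\in\C,\quad\mu\in\tfrac1q\Z,\quad\nu\in\Z^d,\quad k\geq0,
$$
with two properties:
\begin{description}
\item[(R1)] for every $C$, only finitely many terms have $\mu\leq C(1+|\nu|+k)$;
\item[(R2)] for small $t\neq0$, the series converges absolutely for all
$w_j\in\C^*$ and $\ell\in\C$.
\end{description}
This ring contains $K$. It is stable under $\delta$ and under the partial
derivatives. By (R1), its elements are analytic functions of $w$ on the whole
non-archimedean line if $w=\ell$, and on the whole punctured line otherwise. In
particular $\cR\subset\cO$ for every choice of $w$.

\begin{lm}
The substitution $w_j=t^{\sigma_j}$, $\ell=\log t$ embeds the differential ring
$\cR$ in the ring of germs of analytic functions along the ray $t\to0^+$.
\label{embed}
\end{lm}

\pf{Proof} For $0<t<1$, a term is bounded by $|c_{\mu\nu k}|\,t^\epsilon$,
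where $\epsilon={\rm Re}(\mu+\sum\nu_j\sigma_j)-k$. By (R1), only finitely many
terms have $\epsilon$ below a given number $b$. By (R2),
$\sum|c_{\mu\nu k}|\,t^\epsilon$ converges for small $t$, so the other terms
sum to $O(t^b)$. If the function vanishes, the finite part is also $O(t^b)$.
The pairs $(\mu+\sum\nu_j\sigma_j,\,k)$ are distinct, so all terms with
${\rm Re}(\mu+\sum\nu_j\sigma_j)<b$ vanish. Now let $b\to\infty$. \fine

\subsection{Gluing two linear systems}

Consider the collision (\ref{coll}). Rescaling $\lambda$ and $t$, we assume
$|a_i|<1/2$ and $|b_j|>2$. Write $M_\gamma=e^{2\pi i\Lambda}$, where the
eigenvalues of $\Lambda$ have real parts in $[0,1)$. The restrictions of $\rho$
to the two sides of $\gamma$ are the monodromies of fundamental matrices
$$
\Phi_{\rm out}(\lambda)=P(\lambda)\lambda^\Lambda,\qquad
\Phi_{\rm in}(\xi)=Q(1/\xi)\,\xi^\Lambda,
$$
with regular singularities at $0,b_j,\infty$ and at $a_i,\infty$ respectively.
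We can take $P$ and $Q$ holomorphic and invertible on the closed disc of radius
$2$, with $P(0)=Q(0)=\ID$. To see this, take a logarithmic extension with the
required residue at the gluing point, and trivialise the bundle on the
complement of one other singular point.

The following construction is that of \cite{GL,CGL}. We include it because we
need the estimate on the terms.

\begin{lm}
There is a holomorphic function $\tau(t,W)$ of $|t|<1$ and $W\in GL_m(\C)$ with
the following properties.
\begin{description}
\item[a)] $\tau\to1$ as $|t|\,\|W\|\,\|W^{-1}\|\to0$.
\item[b)] Where $\tau\neq0$ there are invertible matrices $G_{\rm out}$ and
$G_{\rm in}$, holomorphic in $(t,W)$ and in $1<|\lambda|\leq\infty$,
$|\lambda|<1$ respectively. They are continuous up to the unit circle, and
$$
G_{\rm out}(\infty)=\ID,\qquad
G_{\rm out}P(\lambda)W=G_{\rm in}Q(t/\lambda)\quad\hbox{on }|\lambda|=1.
$$
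\item[c)] $\tau$, and $\tau G_{\rm out}(\lambda)$ for each $|\lambda|>1$, are
absolutely convergent power series in $t$ and the entries of $W\otimes W^{-1}$.
Their terms of degree $k$ in these entries have order at least $k^2/2m$ in $t$.
\end{description}
\label{glue}
\end{lm}

\pf{Proof} Put $\tilde Q=WQ(t/\lambda)W^{-1}$. Let $\Pi_+$ and $\Pi_-$ be the
projections on the non-negative and on the negative powers of $\lambda$. We
look for $\Psi=G_{\rm out}P=\Psi_++\Psi_-$, where $\Psi_\pm=\Pi_\pm\Psi$. The
conditions are $\Pi_+(\Psi P^{-1})=\ID$ and $\Pi_-(\Psi\tilde Q^{-1})=0$, that
is,
$$
\Psi_+=P-\Pi_+(\Psi_-P^{-1})P,\qquad
\Psi_-=-\Pi_-(\Psi_+\tilde Q^{-1})\tilde Q.
$$
For $i\geq0$ and $l\geq1$ we have
$$
-\Pi_+(\lambda^{-l}P^{-1})P=\sum_{i\geq0}\alpha_{li}\lambda^i,\qquad
-\Pi_-(\lambda^i\tilde Q^{-1})\tilde Q=
\sum_{j\geq1}t^{i+j}W\beta_{ij}W^{-1}\lambda^{-j},
$$
with constant matrices $\alpha_{li}=O((i+1)2^{-i-l})$ and
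$\beta_{ij}=O(j2^{-i-j})$. Write $P=\sum\alpha_{0i}\lambda^i$ and
$\Psi_-=\sum_{j\geq1}\varphi_j\lambda^{-j}$. The equations become
$$
\varphi_j=X_{0j}+\sum_{l\geq1}\varphi_lX_{lj},\qquad
X_{lj}=\sum_{i\geq0}t^{i+j}\alpha_{li}W\beta_{ij}W^{-1}.
$$
The sum of the absolute values of all monomials in all entries of $X$ is at
most $s=C|t|\,\|W\|\,\|W^{-1}\|$, for some constant $C$.

Let $\tau=\det\big(1-(X_{lj})_{l,j\geq1}\big)$, and solve for $\tau\varphi_j$
by Cramer's rule. Expand these infinite determinants in minors. Each term is a
product of entries of $X$ taken from distinct scalar columns. So the expansions
of $\tau$ and of each row of $(\tau\varphi_j)_{j\geq1}$ are majorised by $e^s$,
and $|\tau-1|\leq e^s-1$. This proves a) and gives a summable solution when
$\tau\neq0$.

The entries of $X$ are linear in $W\otimes W^{-1}$. Those in the $j$-th block
of $m$ columns are divisible by $t^j$. So a product of $k$ entries from
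distinct columns has order at least
$\sum_{i=1}^k\lceil i/m\rceil\geq k^2/2m$ in $t$. Now
$G_{\rm out}=\ID+\sum_j\varphi_j\Pi_-(\lambda^{-j}P^{-1})$, and the factors
$\Pi_-(\lambda^{-j}P^{-1})$ are uniformly bounded for $|\lambda|\geq1$. This
proves c).

Put $G_{\rm in}=\Psi\tilde Q^{-1}W$. The function
$\det G_{\rm out}/\det Q(t/\lambda)=\det G_{\rm in}/\det(PW)$ is holomorphic on
the sphere, hence equal to $1$. So both matrices are invertible. \fine

Suppose that $W$ commutes with $\Lambda$ and that $t\neq0$, $\tau\neq0$. Put
$g=t^\Lambda W^{-1}$ and
\begin{equation}
\Phi^W=\left\{\begin{array}{ll}
G_{\rm out}\,\Phi_{\rm out}(\lambda),&|\lambda|>1,\\
G_{\rm in}\,\Phi_{\rm in}(\lambda/t)\,g,&|\lambda|<1.
\end{array}\right.
\label{phiW}
\end{equation}
By b), the two expressions agree on the circle. So $\Phi^W$ is a fundamental
matrix with regular singularities at the points (\ref{coll}) and $\infty$. Its
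monodromy $\rho_g$ is obtained from $\rho$ by conjugating $M_1,\dots,M_p$ by
$g$. The matrix $B=\partial_\lambda\Phi^W(\Phi^W)^{-1}$ is rational in
$\lambda$, with poles of order bounded independently of $W$.

\subsection{Colliding poles}

\pf{Proof of Theorem \ref{thmloc}} Clearly c) implies a). If b) holds,
$T_\gamma^N$ permutes the classes of the composition factors of $\rho$, so a
power of it fixes each of them. Lemma \ref{exist} gives a family with monodromy
$\rho$ over a linear extension of $K$. Lemma \ref{gauge}, with
$\tilde\Phi=\Phi_A$, then gives c). It remains to deduce b) from a).

\vskip 0.1cm\noindent{\it Step 1: the twist parameters.}\/ Choose $q$ and
$\sigma_1,\dots,\sigma_d$ as in Section 3.1, so that the eigenvalues of
$\Lambda$ lie in $\frac1q\Z+\sum\Z\sigma_j$. Then
$$
\Lambda=S_0+\sigma_1S_1+\dots+\sigma_dS_d+\Lambda_{\rm nil},
$$
where all the matrices commute and $\Lambda_{\rm nil}$ is nilpotent. The
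matrices $qS_0,S_1,\dots,S_d$ are semisimple with integer eigenvalues. Put
$$
W=t^{S_0}w_1^{S_1}\cdots w_d^{S_d}\exp(\ell\Lambda_{\rm nil}).
$$
A term of degree $k$ in $W\otimes W^{-1}$ gives monomials of degree $O(k)$ in
the $w_j^{\pm1}$ and $\ell$. By Lemma \ref{glue} c), their order in $t$ is at
least $k^2/2m-O(k)$. Hence $\tau$ and the entries of
$\tau G_{\rm out}(\lambda_0)$ lie in $\cR$, for each $|\lambda_0|>1$.

The substitution of Lemma \ref{embed} gives $W=t^\Lambda$ and $g=\ID$. By the
choice of $\Lambda$, $t\,\|t^\Lambda\|\,\|t^{-\Lambda}\|\to0$ as $t\to0^+$. So
$\tau\to1$, and $\tau\neq0$ in $\cR$.

\vskip 0.1cm\noindent{\it Step 2: non-archimedean rationality.}\/ Let $U$ be a
small disc in $|\lambda|>1$ that contains no $b_j$. Fix $\lambda_0\in U$ and an
entry $f$ of $G_{\rm out}(\lambda_0)$. For $W=t^\Lambda$, the matrix
(\ref{phiW}) has monodromy $\rho$. It has the form (\ref{local}) in the
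coordinates $\lambda/t-a_i$, $\lambda-b_j$ and $1/\lambda$. By Lemma
\ref{gauge}, with $\Phi=\Phi_A$, the function $f$ is linear over $\C(t,A)$.

Choose $w$ as in Section 3.1. By Lemma \ref{embed}, the fraction field of $\cR$
is a common differential subfield of $\cM$ and of the field of meromorphic
germs along the ray. Amalgamate these two fields over it. Since $K\subset\cF$,
the solution $A$ is classical over $\cF$, and $f\in\cM$ is linear over
$\cF(A)$. Propositions \ref{closed} and \ref{orth} give $f\in\cF$.

Now let $w$ be one of $w_1,\dots,w_d,\ell$. As a function of $w$, $f$ is
meromorphic on the non-archimedean line or punctured line. We have just shown
that it is meromorphic at each end. Hence it is rational in $w$.

\vskip 0.1cm\noindent{\it Step 3: complex rationality.}\/ For some $e$, the
elements $w^i\tau$ and $w^i\tau f$, $0\leq i\leq e$, are therefore linearly
dependent with coefficients independent of $w$. Their Wronskian in $w$ is zero
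in $\cR$, so it is zero as a function of the complex variables $t,w_j,\ell$.
One value of $e$ serves for uncountably many $\lambda_0\in U$, hence for all of
them.

Fix complex values of $t$ and of the variables other than $w$, such that
$\tau\not\equiv0$ in $w$. Let $L_U$ be the field of meromorphic functions on
$U$. The vanishing of the Wronskians shows that
$$
\Phi^W|_U\in GL_m(L_U(w)).
$$
The matrix $B$ is determined linearly by its values at finitely many points of
$U$. So its entries lie in $\C(\lambda,w)$.

\vskip 0.1cm\noindent{\it Step 4: the character is constant.}\/ Let
$V\subset L_U(w)$ be the valuation ring at $w=\infty$, and let
$V_0=V\cap\C(\lambda,w)$. The $V_0$-module
$$
\{v\in\C(\lambda,w)^m:\ (\Phi^W)^{-1}v\in V^m\}
$$
lies between $w^{-c}V_0^m$ and $w^cV_0^m$ for some $c$, so it is free of rank
$m$. It is stable under $\partial_\lambda-B$, because $\partial_\lambda$
preserves $V$. A basis of it gives a rational gauge transformation after which
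the matrix of the system has entries in $V_0$. Away from finitely many values
of $\lambda$, this new matrix converges locally uniformly as $w\to\infty$.
Every loop can be deformed to avoid those values. So the trace of $\rho_g$ on
any loop is bounded as $w\to\infty$. If $w=w_j$, the same argument applies as
$w\to0$.

These traces are Laurent polynomials in the $w_j$ and polynomials in $\ell$.
Hence they do not depend on $w$, and this holds for each variable $w$. The
values $w_j=t^{\sigma_j}$, $\ell=\log t$ give $g=\ID$. The values
$w_j=t^{\sigma_j}e^{-2\pi iq\sigma_j}$, $\ell=\log t-2\pi iq$ give
$g=M_\gamma^q$. Therefore $T_\gamma^q$ fixes $\chi$. \fine

\subsection{Monodromy along simple closed curves}

\pf{Proof of Theorem \ref{thmglob}} If the orbit of $\chi$ is finite, so is the
orbit of each composition factor of $\rho$. The solution is then classical by
Lemmata \ref{exist} and \ref{gauge}.

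Now let $A$ be classical and let $\gamma$ be a simple closed curve. On a
non-empty open subset of the universal covering of the configuration space,
$\gamma$ is represented by a circle around a tight cluster of poles. Choose a
point of this subset where $A$ is holomorphic, and shrink the cluster along a
line (\ref{coll}). By Theorem \ref{thmloc}, a power of $T_\gamma$ fixes $\chi$.

To make the power uniform, fix a loop $\alpha$. The sequence
$k\mapsto\chi(T_\gamma^k\alpha)$ has the form $\sum_xp_x(k)x^k$. The $p_x$ are
polynomials, and the $x$ are monomials in the eigenvalues of $M_\gamma^{\pm1}$.
Since the sequence is periodic, the $p_x$ are constant and the $x$ that occur
are roots of unity. They have degree at most $m!$ over the finitely generated
field spanned by the entries of the $M_k$. There are finitely many such roots
of unity. This proves a).

For b), replace $N$ by $m!\,N$ and $\rho$ by a composition factor. Then
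$T_\gamma^N\rho$ is conjugate to $\rho$. So $M_\gamma^N=gh$, where $g$ commutes
with the monodromy matrices outside $\gamma$ and $h$ with those inside. In
particular $g$, $h$ and $M_\gamma$ commute.

Let $g_a$ and $h_b$ be the eigenvalues of $g$ and $h$. For each non-zero joint
generalised eigenspace, let $d_{ab}$ be its dimension and $x_{ab}=g_ah_b$ the
eigenvalue of $M_\gamma^N$ on it. The outer matrices preserve the generalised
eigenspaces of $g$, and the inner ones preserve those of $h$. Taking
determinants on these spaces, we see that the numbers
\begin{equation}
\prod_bx_{ab}^{d_{ab}},\qquad\prod_ax_{ab}^{d_{ab}}
\label{dets}
\end{equation}
are monomials of bounded degree in the eigenvalues of the $M_k^{\pm1}$.

For fixed $(d_{ab})$, the points $(x_{ab})=(g_ah_b)$ form an algebraic torus,
and (\ref{dets}) is a homomorphism on it. Its kernel is finite. Indeed, suppose
that real numbers $\xi_{ab}=\xi_a+\xi_b'$ satisfy
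$\sum_bd_{ab}\xi_{ab}=\sum_ad_{ab}\xi_{ab}=0$. Then $\sum d_{ab}\xi_{ab}^2=0$,
so they vanish. There are finitely many patterns $(d_{ab})$, so there are
finitely many possible $x_{ab}$. Each has a positive power that is a monomial
in the numbers (\ref{dets}). \fine

\subsection{Pseudo-reflections}

\pf{Proof of Theorem \ref{thmrefl}} By Theorem \ref{thmglob}, it suffices to
show that its conclusion b) makes the orbit of $\chi$ finite. This is a
statement about the punctured sphere, so we may relabel the punctures. After a
twist by a representation of rank one, we have $M_i=\ID+v_if_i$ for $i<n$, with
columns $v_i$ and rows $f_i$. Put $M=M_n$, and define a matrix $\Gamma(x)$ of
size $n-1$ by
$$
\Gamma_{ij}(x)=\delta_{ij}-\Delta_{ij}+f_iM(M-x)^{-1}v_j,\qquad
\Delta_{ij}=\left\{\begin{array}{ll}f_iv_j,&i<j,\\0,&i\geq j.\end{array}\right.
$$
For $S=\{i_1<\dots<i_s\}$ we have
$M_{i_1}\cdots M_{i_s}=\ID+v_S(1-\Delta_S)^{-1}f_S$. Hence the principal minor
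of $\Gamma$ on $S$ is
$$
\det\Gamma_S(x)={\det(M_{i_1}\cdots M_{i_s}M-x)\over\det(M-x)}.
$$
The product $M_{i_1}\cdots M_{i_s}M$ is the monodromy of a simple closed curve.
So the principal minors take finitely many values along the orbit.

Call $\Gamma_{i_1i_2}\Gamma_{i_2i_3}\cdots\Gamma_{i_si_1}$, with distinct
indices, a {\it cycle product.}\/ If all principal minors of a matrix vanish,
so do all its cycle products. Indeed, a shortest non-zero cycle has no non-zero
chord, so up to sign its product is the minor on its indices. Minors and cycle
products are homogeneous. It follows that the cycle products are integral over
the ring generated by the principal minors. Thus each cycle product of
$\Gamma(x)$ takes finitely many values in $\C(x)$ along the orbit.

The entries of $\Gamma(x)$ have the fixed denominator $\det(M-x)$, and a
non-zero polynomial has finitely many factorisations up to scalars. Therefore
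each function
$$
\Gamma_{i_1i_2}(x_1)\Gamma_{i_2i_3}(x_2)\cdots\Gamma_{i_si_1}(x_s)
$$
of $s$ independent variables also takes finitely many values. By expanding at
$x=0$ and $x=\infty$, we obtain every number $f_iM^kv_j$, $k\in\Z$, as a fixed
linear functional of $\Gamma_{ij}(x)$. So the functions above determine all
products of the numbers $f_iM^kv_j$ around cycles. The trace of any word in the
monodromy matrices is a polynomial in these products, with coefficients that
depend only on the local eigenvalues. Hence the orbit of $\chi$ is finite.
\fine

\subsection{Classical solutions with four poles}

\pf{Proof of Theorem \ref{thmex}} By an affine change of $\lambda$, put the
poles at $0,1,u,\infty$. Along any line, $u$ is a rational function of $t$.
Every irreducible representation is the monodromy of a Fuchsian system
\cite{AB}, hence of a solution of (\ref{sch}). By Lemma \ref{gauge}, this
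solution is classical as soon as its monodromy is that of a family over a
classical extension of $\C(u)$. The families in a) and c) have
quasi-permutation monodromy. Such Riemann--Hilbert problems were solved in
theta functions by Korotkin \cite{Kor}.

\vskip 0.1cm
a) Let $\varepsilon=e^{2\pi i/3}$ and $E=\C/\Z[\varepsilon]$, with Weierstrass
functions $\wp$, $\zeta$, $\sigma$. A suitable affine function $\lambda(z)$ of
$\wp'(z)$ makes $E$ a cyclic triple covering of the sphere, branched over
$0,1,\infty$. Define $p(u)$ by $\lambda(p)=u$, fix $\theta\notin\Q$, and put
$$
\psi(z)={\sigma(z-p)^\theta\,\sigma(z+\theta p)\over\sigma(z)^{\theta+1}},
\qquad
\Phi=\Big(\wp(\varepsilon^jz)^k\,\psi(\varepsilon^jz)\Big)_{k,j=0,1,2}.
$$
Both $\partial_z\log\psi$ and $\partial_p\log\psi$ are elliptic functions of
$z$. Their coefficients lie in the field $L$ generated by the values of
$\wp,\wp',\zeta$ at $p$ and $\theta p$. Since $1,\wp,\wp^2$ is a basis of
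$\C(E)$ over $\C(\lambda)$, the matrix $\Phi$ is a family over $L$. The field
$L$ is classical over $\C(u)$. Indeed ${\rm d}p/{\rm d}u$ is algebraic, the
point $\theta p\in E$ is a step of type iii), and the values of $\zeta$ are
quadratures.

The matrices $M_0$, $M_1$, $M_\infty$ permute the three coordinate axes
cyclically, and $M_0^3=M_1^3=\ID$. The matrix $M_u$ is diagonal, with
eigenvalues $e^{2\pi i\theta},1,1$. So the monodromy is irreducible. Moving $p$
around a cycle of $E$ multiplies the monodromy of $\psi$ along a dual cycle by
$e^{\pm2\pi i\theta}$. The monodromy of $\psi$ is one of the three constituents
of the pull-back of $\rho$ to $E$. Since $\theta\notin\Q$, the orbit of $\rho$
is infinite.

\vskip 0.1cm
b) Apply Katz's middle convolution $MC_\mu$, with $\mu$ very general, to the
representation of a). It preserves irreducibility, is invertible and commutes
with the braid action \cite{Katz,DR}. So the result $\rho'$ is irreducible and
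has infinite orbit. Its rank is $2+2+1=5$. Its generators at $0$ and $1$ are
semisimple with eigenvalues $\mu\varepsilon,\mu\varepsilon^2,1,1,1$. Its
generator at $u$ is semisimple with eigenvalues
$\mu e^{2\pi i\theta},1,1,1,1$. The generator at $\infty$ is not scalar, for
otherwise the orbit would be finite.

The fibre of $\rho'$ at $\lambda$ is the parabolic cohomology of $\rho$ twisted
by $(x-\lambda)^\nu$, where $\mu=e^{2\pi i\nu}$. The corresponding de Rham
cohomology is defined over $L(\lambda)$. So is its Gauss--Manin connection in
$\lambda$ and $u$, which has regular singularities in $\lambda$ \cite{Del}.
Thus $\rho'$ is the monodromy of a family over a finite extension of $L$, and
its solutions are classical.

Let $G$ be the Zariski closure of the image of $\rho'$. Since $5$ is prime,
Clifford's theorem leaves three cases: $G^0$ is scalar, $G$ is monomial, or
$G^0$ is irreducible. The generator at $u$ shows that ${\rm Lie}\,G$ contains a
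projector of rank one. This excludes the first case. A monomial matrix with a
cycle of length $k>1$ has among its eigenvalues a coset of the $k$-th roots of
unity. So in the second case our three generators would be diagonal, which is
impossible.

In the third case, let $D$ and $D'$ be the image and the kernel of the
projector. Decompose ${\rm Lie}\,G$ under its adjoint action. Irreducibility
shows that ${\rm Lie}\,G$ contains all of ${\rm Hom}(D,D')$ and
${\rm Hom}(D',D)$. Hence $G=GL_5(\C)$.

\vskip 0.1cm
c) Consider the curves $C_u:\ y^5=\lambda(\lambda-1)(\lambda-u)$ of genus $4$,
studied in \cite{dJN}. Each non-trivial eigenspace of the covering group in
$H^1(C_u,\C)$ has dimension $2$. The forms
$$
\omega=(\alpha+\beta\lambda)\,{{\rm d}\lambda\over y^4}
$$
are holomorphic, so they fill one eigenspace. Hence $\omega$ has constant
periods precisely when $\alpha(u),\beta(u)$ solve a linear system over $\C(u)$,
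which is hypergeometric. Take a non-zero solution. Then
$\partial_u\omega={\rm d}h$, with $h$ rational on $C_u$ over
$\C(u,\alpha,\beta)$. Put $\psi=\exp\int(\omega+h\,{\rm d}u)$. The values of
$y^k\psi$, $0\leq k\leq4$, on the five sheets form a family over
$\C(u,\alpha,\beta)$.

Its monodromy $\rho$ is induced from the character $\exp\oint\omega$. The five
conjugates of this character are distinct, because a non-zero holomorphic form
cannot have purely imaginary periods. So $\rho$ is irreducible, and its
solutions are classical. Each generator permutes the five sheets cyclically, so
none is scalar.

Now let $A$ be a solution with monodromy $\bar\rho$. The pull-back of
(\ref{fuchs}) to $C_u$ is meromorphically equivalent to a sum of five
non-isomorphic holomorphic connections of rank one. This decomposition is
unique, so it is defined over a finite extension of $\C(u,A)$. One summand has
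the constant monodromy $\exp\oint\bar\omega$. It is a horizontal section of the
universal vector extension of the Jacobian $J$ of $C_u$. Hence its underlying
line bundle $f\in J$ lies in the Manin kernel of $J$ (see \cite{BP}). Up to
sign, $f$ is the class of $\bar\omega$ in
$H^{0,1}(C_u)/H^1(C_u,2\pi i\Z)$. We choose the initial value of $\omega$
outside a countable set, so that $f$ is not torsion.

The variety $J$ has no isotrivial factor. Indeed, the part of $H^1(C_u,\Q)$
with finite monodromy is stable under the covering group, and the monodromy on
each eigenspace is irreducible. So this part is zero or everything. The second
case would make $J$ isotrivial, contrary to Torelli's theorem.

For such a $J$, the points of the Manin kernel that are algebraic over $\C(u)$
are torsion, by Manin's theorem of the kernel (see \cite{BP}). Moreover, all
points of the Manin kernel are orthogonal to the constants, by the theorem of
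Hrushovski and Sokolovi\'c (see \cite{Hr}). So $f$ is not algebraic over
$\C(u)$, and it is orthogonal to the constants. By Proposition \ref{orth}, $A$
is not classical. Finally, by Theorem \ref{thmglob} the orbit of $\bar\rho$ is
infinite, and hence so is that of $\rho$. \fine

\end{document}
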